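\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSU}{PSU}
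\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\drop}{drop}

\theoremstyle{definition}\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{conj}[defn]{Conjecture}

\title[Classical groups as characteristic quotients of $F_2$]{Classical groups of large rank as characteristic quotients of the free group of rank 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite simple group of Lie type of sufficiently large rank, over any finite field of odd order, is the quotient of the free group $F_2$ by a characteristic subgroup. Each such group $G$ arises from at least $|G|^\varepsilon$ different characteristic subgroups, where $\varepsilon>0$ is an absolute constant. So in rank 2 the ``baby'' Wiegold conjecture fails, polynomially often, throughout all six classical families. We use a modular curve to produce many $\Aut(F_2)$-invariant local systems on the punctured torus. These are imprimitive, but their convolutions with one fixed local system of rank 9 have full classical monodromy.
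\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$, write $\cN_n(G)$ for the set of normal subgroups of the free group $F_n$ whose quotient is isomorphic to $G$. The group $\Aut(F_n)$ permutes this set, and its fixed points are the kernels that are characteristic in $F_n$. When there is a fixed point, $G$ is called a \emph{characteristic quotient} of $F_n$. Wiegold's conjecture predicts that the action is transitive when $G$ is simple and $n\ge3$. It has the following weak form.

\begin{conj}[``Baby Wiegold'' \cite{Lub11}]\label{conj_baby}
If $n\ge 3$, then no finite simple group is a characteristic quotient of $F_n$.
\end{conj}

Hanany \cite{Han26} recently proved that, for $n\geq 3$, each simple algebraic group over $\bZ$ gives a counterexample over at most finitely many prime fields.

The case $n=2$ behaves differently. Chen, Lubotzky and Tiep \cite{CLT} discovered that $\PSL_3(\bF_q)$ and $\PSU_3(\bF_q)$ are characteristic quotients of $F_2$ for all $q\ge7$, while $\PSL_2(\bF_q)$ never is. They asked for examples of unbounded Lie rank, and for alternating examples. Hanany \cite{Han25} supplied both. He obtained infinitely many alternating groups and, for each $r\ge3$, the groups $\PSL_{\binom r2}(\bF_q)$ for infinitely many $q$.

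These examples of Lie type are specializations of particular representations of the braid group $B_4$, depending on one or two parameters. They are all of type $A$, and they occur in a sparse set of ranks. One might conclude that characteristic simple quotients of $F_2$ are special. Our main result says that in large rank and odd characteristic they are the rule.

\begin{thm}[see \S\ref{section_proof}]\label{thm_main}
There are absolute constants $r_0$ and $\varepsilon>0$ with the following property. Let $G$ be a finite simple group of Lie type of rank at least $r_0$ over a field of odd order. Then $F_2$ has at least $|G|^\varepsilon$ characteristic subgroups $R$ with $F_2/R\cong G$.
\end{thm}

The groups in question are
$$\PSL_d(\bF_q),\quad \PSU_d(\bF_q),\quad \PSp_d(\bF_q),\quad \Omega_d(\bF_q),\quad \mathrm{P}\Omega^+_d(\bF_q),\quad \mathrm{P}\Omega^-_d(\bF_q)$$
with $q$ odd and $d$ large. The threshold for $d$ does not depend on $q$, and $q=3$ is allowed. Since $|\cN_2(G)|\le |G|$, the count is best possible apart from the value of $\varepsilon$. In \S\ref{section_noncongruence} we deduce that every one of these groups is a counterexample, in at least $|G|^\varepsilon$ ways, to a conjecture of Chen \cite{Chen18} on noncongruence modular curves.

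We do not start from a representation of $B_4$. We view $F_2$ as the fundamental group of a punctured torus $\bT^\circ$, and look for local systems that are invariant under its mapping class group $\GL_2(\bZ)$. The proof has three steps.

First, we find many invariant local systems. The sphere $\bT/\pm1$, with the three points of order two removed, has a finite mapping class group. A symmetric local system on it can be pulled back to the torus and pushed forward along multiplication by 2. The result $M$ is invariant and has a number of moduli quadratic in its rank. But it is induced from a subgroup of index 4, so its monodromy is imprimitive.

Second, we convolve $M$, using the group law of $\bT$, with a fixed local system $K$ that is induced along multiplication by 3. Convolution respects invariance and duality, and it loses only a bounded amount of information about $M$. The rank of $M*K$ is $27\delta+32n$ for two nearly independent parameters $\delta$ and $n$ of the input, which lets us reach every large dimension.

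Third, we prove that $M*K$ has full classical monodromy. We arrange that a power of the loop around the puncture acts with rank at most 192. An explicit calculation with $24\times 24$ matrices shows that the conjugates of this element generate a primitive group. A theorem of Hall, Liebeck and Seitz \cite{HLS92} then identifies the group.

Several of the ingredients are known. Convolution on elliptic curves and abelian varieties was developed by Katz \cite{Kat15} and by Kr\"amer and Weissauer \cite{KW15}. Katz's middle convolution on the line \cite{Kat96} commutes with braiding \cite{DR00}, and it has been used to study finite mapping class group orbits \cite{LLL23}. So has pullback from the thrice-punctured sphere \cite{Dor01}. Proving big monodromy from elements of small rank is a standard strategy; see for example \cite{Hal08}. The form of Theorem \ref{thm_main} is modelled on results about Hurwitz groups of large rank \cite{LTW00}. We use the classification of finite simple groups, through \cite{HLS92}.

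Our method needs the eigenvalue $-1$ of $K$ to differ from $1$, so it leaves characteristic 2 open. It also says nothing about Conjecture \ref{conj_baby}, or about the conjecture of \cite{Han25} that all large alternating groups are characteristic quotients of $F_2$.

\subsection*{Organization of the paper}
In \S\ref{section_convolution}, we define the convolution and compute its behavior near the puncture.

In \S\ref{section_flexible}, we construct the local systems $M$.

In \S\ref{section_monodromy}, we determine the monodromy group of $M*K$.

In \S\ref{section_proof}, we adjust the dimension and the type of the form, count the quotients, and prove Theorem \ref{thm_main}.

In \S\ref{section_noncongruence}, we give the application to modular curves.

\section{Invariant quotients and convolution on the torus}\label{section_convolution}

\subsection{Generalities on invariant local systems}
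Let $\bT=\bR^2/\bZ^2$ and $\bT^\circ=\bT\setminus\{0\}$. Let $F\cong F_2$ be the fundamental group of $\bT^\circ$, based near $0$, and let $c\in F$ be the small positive loop around $0$. It is the commutator of a basis, and it normally generates $[F,F]$. The linear action of $\GL_2(\bZ)$ on $\bT^\circ$ induces Nielsen's isomorphism $\GL_2(\bZ)\cong\Out(F)$. We write $[n]$ for multiplication by $n$ on $\bT$, and $\bT[n]$ for its kernel.

Let $\bF$ be a finite field of odd characteristic $p$. We identify local systems of finite-dimensional $\bF$-vector spaces on $\bT^\circ$ with $F$-modules, and we extend scalars to $\Fbar$ whenever eigenvalues are discussed. For a local system $M$, let $M(t)$ be the stalk at $t$, let $M[\nu]$ be the generalized $\nu$-eigenspace of $c$, and let $\drop M$ be the rank of $c-1$.

\begin{defn}
A local system $M$ on $\bT^\circ$ is \emph{invariant} if for all $\gamma\in\GL_2(\bZ)$ we have $\gamma^*M\cong M$ when $\det\gamma=1$, and $\gamma^*M\cong M^*$ when $\det\gamma=-1$.
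\end{defn}

A module and its dual have the same projective kernel. This gives the following.

\begin{prop}\label{prop_characteristic}
If $H$ is invariant, then the kernel of $F\to\PGL(H)$ is characteristic.\qed
\end{prop}

\subsection{The local system $K$}\label{ss_K}
Let $x:\bT\to S:=\bT/\pm1$ be the quotient map onto a sphere. The eight points of order 3 have four images in $S$. Up to isomorphism there is exactly one rank one local system on the complement of these four points with monodromy $-1$ around each. Let $\chi$ be its pullback to $\bT\setminus\bT[3]$, and put
$$K:=[3]_*\chi.$$
By uniqueness, $\gamma^*K\cong K$ for all $\gamma\in\GL_2(\bZ)$. Near $0$ we have
$$K=\bigoplus_{\beta\in(\bZ/3)^2}K_\beta,$$
where the line $K_\beta$ is the stalk of $\chi$ near $\beta/3$. An element of $F$ with homology class $e\in\bZ^2$ sends $K_\beta$ to $K_{\beta+e}$. The loop $c$ acts by $1$ on $K_0$ and by $-1$ on the other eight lines. So $\rk K=9$ and $\drop K=8$. The group $[F,F]$ acts nontrivially on each line, so $K^{[F,F]}=0$. Finally $F$ acts by signed permutation matrices, so $K$ has an invariant symmetric form with an orthonormal basis.

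\subsection{Convolution}
For a local system $\cL$ on a punctured surface, write $H^1_!$ for the image of $H^1_c\to H^1$. Let
$$\cC=\{(t,P)\in\bT^\circ\times\bT^\circ: t\ne P\},\qquad \Sigma_P=\bT\setminus\{0,P\}.$$
Both projections $\cC\to\bT^\circ$ are fibre bundles, and the fibre over $P$ is $\Sigma_P$.

\begin{defn}
Given a local system $M$ on $\bT^\circ$, let $\cL$ be the local system on $\cC$ with stalks $M(t)\otimes K(P-t)$. We define local systems $M*K\subset\cH(M)$ on $\bT^\circ$ by
$$\cH(M)(P)=H^1(\Sigma_P,\cL),\qquad (M*K)(P)=H^1_!(\Sigma_P,\cL).$$
\end{defn}

\begin{prop}\label{prop_basic}
Let $M$ and $U$ be local systems on $\bT^\circ$.
\begin{enumerate}
\item $\rk\cH(M)=18\rk M$ and $\rk(M*K)=9\drop M+8\rk M$.
\item $(M*K)^*\cong M^**K$. A nondegenerate invariant symmetric, alternating or Hermitian form on $M$ gives a nondegenerate invariant alternating, symmetric or Hermitian form on $M*K$, respectively.
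\item If $M$ is invariant, so is $M*K$.
\item $\Hom_F(U,\cH(M))\cong\Hom_F(M^*,\cH(U^*))$.
\end{enumerate}
\end{prop}

\begin{proof}
In $\pi_1(\Sigma_P)$, the normal closure of the loop around $P$ acts trivially on $M$, and acts on $K$ through all of $[F,F]$. Hence $H^0(\Sigma_P,\cL)=0$ for every $M$. By duality $H^2_c(\Sigma_P,\cL)=0$ as well.

(a) Since $\Sigma_P$ has Euler characteristic $-2$, we get $\dim H^1=2\rk\cL$. The space $H^1_!$ is the kernel of the restriction from $H^1$ to small circles around $0$ and $P$. This restriction is onto because $H^2_c=0$. The monodromies along the two circles are $c\otimes1$ and $1\otimes c$. So
$$\dim H^1_!=\drop M\cdot\rk K+\rk M\cdot\drop K.$$

(b) This is Poincar\'e duality, combined with the form on $K$. The cup product on $H^1$ is anticommutative, and a skew-Hermitian form is a multiple of a Hermitian one.

(c) Each $\gamma\in\GL_2(\bZ)$ acts diagonally on $\cC$, and $\gamma^*K\cong K$. Thus $\gamma^*(M*K)\cong(\gamma^*M)*K$. Now use (b).

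(d) Consider $H^1(\cC,\,M(t)\otimes K(P-t)\otimes U^*(P))$. Along the projection to $P$ the fibrewise $H^0$ vanishes, so the Leray spectral sequence identifies this group with $H^0(\bT^\circ,\cH(M)\otimes U^*)$. Since $[-1]^*K\cong K$, the same argument along the projection to $t$ identifies it with $H^0(\bT^\circ,M\otimes\cH(U^*))$.
\end{proof}

\subsection{The monodromy near the puncture}

\begin{prop}\label{prop_local}
Let $M$ be a local system on $\bT^\circ$, and let $H=M*K$.
\begin{enumerate}
\item If $\nu\neq1$ is an eigenvalue of $c$ on $\cH(M)$, then $\nu$ or $-\nu$ is an eigenvalue of $c$ on $M$.
\item Suppose that $\lambda\ne\pm1$, that $c$ is scalar on $M[\lambda]$, and that $M[-\lambda]=0$. Then $H[\lambda]=0$, the element $c$ is scalar on $H[-\lambda]$, and
$$H[-\lambda]\cong M[\lambda]\otimes K[-1].$$
Here $\phi\otimes\kappa$ corresponds to the class of the short segment from $0$ to $P$ with coefficient $\phi\otimes\kappa$, under the identification of $H^1$ with locally finite homology.
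\end{enumerate}
\end{prop}

\begin{proof}
Fix a small disc $D$ centred at $0$, and let $P$ travel around a smaller circle. On $D_P=D\setminus\{0,P\}$ the monodromy of $\cL$ is abelian. Along $\partial D$ it is $z=c\otimes c$. Decompose $\cL|_{D_P}=\bigoplus_\nu\cL_\nu$ into generalized eigenspaces of $z$.

Outside $D$, the family of local systems extends across $P=0$. So $c$ acts trivially on the cohomology of $\Sigma_P\setminus D$. Inside $D$, we can trivialize the family of spaces by rotating $t$ and $P$ together. One full rotation acts on $\cL$ by $z$. So $c$ acts on the cohomology of $(D_P,\partial D)$ through the automorphism $z$ of the coefficients. If $\nu\ne1$, then $\cL_\nu$ has no cohomology on $\partial D$. The exact sequences of the pair $(\Sigma_P,\Sigma_P\setminus D)$, with and without compact supports, now give
$$\cH(M)[\nu]=H^1(D_P,\cL_\nu),\qquad H[\nu]=H^1_!(D_P,\cL_\nu)\qquad(\nu\ne1).$$
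This proves (a), since the eigenvalues of $c$ on $K$ are $\pm1$.

In the situation of (b), $\cL_\lambda=M[\lambda]\otimes K[1]$ extends across $P$ and has no cohomology on $D\setminus\{0\}$. So $H[\lambda]=0$. The system $\cL_{-\lambda}=M[\lambda]\otimes K[-1]$ is a sum of copies of a rank one system whose three boundary monodromies $\lambda,-1,-\lambda$ are nontrivial. For such a system on a pair of pants, $H^1_c=H^1$ is a line spanned by the segment joining two punctures.
\end{proof}

Keep the hypotheses of (b). For a primitive vector $e\in\bZ^2$, let $a_e$ be the closed geodesic in the direction $e$ that passes just to the left of $0$. For $i\in\bZ$ we \emph{compress} $a_e^i$ to an eigenspace: we apply it, and then project back along the other generalized eigenspaces of $c$. Let
$$A_i(e)\in\End M[\lambda],\qquad B_i(e)\in\End K[-1],\qquad C_i(e)\in\End H[-\lambda]$$
be these compressions. Each $a_e$ has its own base point near $0$. We compare base points along paths in a small punctured disc. The choice of path is irrelevant, because $c$ is scalar on all three eigenspaces.

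The next lemma is a Picard--Lefschetz calculation.

\begin{lemma}\label{lemma_compression}
For each $k\ne0$ there are nonzero scalars $\eta_i$ such that
$$C_k(e)=\sum_i\eta_i\,A_i(e)\otimes B_{k-i}(e),$$
where $i$ runs over the integers from $0$ to $k$ inclusive.
\end{lemma}

\begin{proof}
Choose coordinates in which $e=(1,0)$ and $P=(0,y)$, with $y>0$ small. Write $a=a_e$. Move $P$ horizontally through $k$ turns. The short segment is carried to the arc
$$\gamma_k(s)=(ks,ys),\qquad 0<s<1.$$
Throughout the motion, the arc stays strictly between the heights of the two punctures. So $a^k(\phi\otimes\kappa)$ is the class of $\gamma_k$ with the transported coefficient.

To find its component in $H[-\lambda]$, we pair it with $H^*[-\lambda^{-1}]$. That space is spanned by short segments with coefficients $\phi^*\otimes\kappa^*$, where $\phi^*\in M^*[\lambda^{-1}]$ and $\kappa^*\in K^*[-1]$. Such a coefficient is an eigenvector of both local monodromies, with eigenvalues different from 1. So the class is represented by a compact cycle. This cycle is the truncated short segment, plus nonzero multiples of two tiny circles around $0$ and $P$.

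The arc $\gamma_k$ meets each circle once, and crosses the truncated segment once at $s=i/k$ for every $i$ strictly between $0$ and $k$. The circles correspond to $i=0$ and $i=k$. At the $i$th intersection, $t$ has made $i$ horizontal turns just above the puncture, and $P-t$ has made $k-i$. Up to a nonzero constant, the contribution of this intersection is therefore
$$\phi^*(a^i\phi)\,\kappa^*(a^{k-i}\kappa).$$
The pairing of two short segments is a fixed nonzero multiple of $\phi^*(\phi)\kappa^*(\kappa)$. The formula follows.
\end{proof}

From \S\ref{ss_K} we read off the operators $B_i(e)$. For $\beta\ne0$,
\begin{equation}\label{eq_B}
B_i(e)K_\beta=K_{\beta+ie}\ \text{ if }\beta+ie\ne0,\qquad B_i(e)K_\beta=0\ \text{ otherwise.}
\end{equation}

\section{A large family of invariant local systems}\label{section_flexible}

\subsection{A symmetric free quotient of $\Gamma_0(N)$}
Let $\Delta=\PSL_2(\bZ)$, acting on the upper half plane $\bH$, and let $T\in\Delta$ be $z\mapsto z+1$. Let $\varsigma$ denote both $z\mapsto-\bar z$ and the automorphism of $\Delta$ it induces. Write $\Delta(n)$ for the principal congruence subgroups. For a prime $N$, let $\Delta_0\le\Delta$ be the stabilizer of $\infty\in\bP^1(\bF_N)$. It has two cusps $\infty$ and $0$, of widths $1$ and $N$.

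Let $Q$ be the free group on $x_1,y_1,\ldots,x_4,y_4$, and put $\partial=\prod_i[x_i,y_i]$. Let $\bar Q$ be a second copy of $Q$, with corresponding element $\bar\partial$.

\begin{lemma}\label{lemma_theta}
For every large prime $N$ there is a surjection $\theta:\Delta_0\to Q*\bar Q$ such that
\begin{enumerate}
\item $\theta$ kills the stabilizer of the cusp $0$;
\item $\theta(T)$ is conjugate to $\partial\,\bar\partial^{-1}$;
\item up to an inner automorphism, $\theta\circ\varsigma$ is $\theta$ followed by the exchange of $Q$ and $\bar Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the compact modular curve $X_0(N)$. The map $\varsigma$ is an orientation reversing involution of $X$ that fixes $\infty$. The surface $X/\varsigma$ is tiled by copies of the fundamental triangle of $\PGL_2(\bZ)$, indexed by $\bP^1(\bF_N)$. A side of a tile lies in the boundary only if the corresponding generating reflection fixes the index of the tile. Each of the three reflections has at most two fixed points, so $X/\varsigma$ has at most six boundary circles.

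The genus of $X$ tends to infinity with $N$. By the classification of surfaces, for large $N$ the interior of $X/\varsigma$ contains an orientable subsurface $Z$ of genus 4 with one boundary circle. Join $\partial Z$ to $\infty$ by an arc. Let $Y\subset X$ be the preimage of a thin neighborhood of $Z$ and this arc. Then $Y$ is a boundary connected sum of two copies of $Z$, which are exchanged by $\varsigma$, and $Y$ contains $\infty$.

Collapse the closure of $X\setminus Y$ to a point, and remove $\infty$. We get a punctured surface of genus 8 with fundamental group $Q*\bar Q$. The involution $\varsigma$ exchanges the two factors. After naming the factors suitably, the loop around the puncture is $\partial\,\bar\partial^{-1}$. Take $\theta$ to be the composite $\Delta_0\to\pi_1(X\setminus\{\infty\})\to Q*\bar Q$.
\end{proof}

From now on we fix a prime $N\equiv7\pmod{120}$ for which the lemma holds. Thus $N\equiv1\pmod 3$, while $N\not\equiv1$ modulo $5$ and modulo $8$. Constants depending only on $N$ are absolute.

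\subsection{The classical input}\label{ss_input}
Let $q$ be a power of the odd prime $p$. The field $\bF$, and a space $W$ of dimension $m$ over $\bF$, depend on the kind of group $G$ we wish to obtain:
$$\begin{array}{l|c|l|c|c}
G & \bF & \text{form on }W & s_0 & j\\ \hline
\text{linear} & \bF_q & \text{none} & S_8\oplus S_5 & 8\\
\text{unitary} & \bF_{q^2} & \text{Hermitian} & S_5 & 5\\
\text{symplectic} & \bF_q & \text{symmetric} & S_8 & 8\\
\text{orthogonal} & \bF_q & \text{alternating} & S_8 & 8
\end{array}$$
Here is the meaning of the last two columns. For $i\in\{5,8\}$, Zsigmondy's theorem \cite{Zsi92} provides a prime $\ell_i$ modulo which $p$ has order $i\,[\bF:\bF_p]$. Then $\ell_5\equiv1\pmod{10}$ and $\ell_8\equiv1\pmod8$. In particular $\ell_i\ne N$ and $\ell_i>i+2$.

Let $S_i$ be multiplication by an element of order $\ell_i$ on the extension of $\bF$ of degree $i$. It has $i$ distinct eigenvalues, forming one Galois orbit over $\bF$. When $\bF=\bF_q$ we have $\ell_8\mid q^4+1$, so $S_8$ preserves a nondegenerate symmetric form and a nondegenerate alternating form. When $\bF=\bF_{q^2}$ we have $\ell_5\mid q^5+1$, so $S_5$ preserves a nondegenerate Hermitian form. We put $\ell=\ell_j$.

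For a space with a form, write $I(\cdot)$ for the isometry group and $I(\cdot)'$ for its derived group. When there is no form, $I(\cdot)$ is the general linear group. We take $m$ large, and fix
$$s=s_0\perp u\perp1\in I(W),\qquad k:=\operatorname{rank}(s-1),$$
where $u$ is unipotent. The element $s$ has odd order and determinant 1, so it lies in $I(W)'$.

There is an automorphism $\tau$ of $I(W)$ such that $\tau^2=1$ and $\tau(s)=s^{-1}$, and such that twisting $W$ by $\tau$ gives $W^*$. In the linear case, choose a nondegenerate symmetric form for which $s$ is self-adjoint, and let $\tau$ be the inverse adjoint. In the other cases, $s$ is a product of two involutions that are orthogonal, skew-symplectic or anti-unitary, according to the form \cite[Theorem A]{RV}. Let $\tau$ be conjugation by one of them.

For large $m$ the quasisimple group $I(W)'$ is 2-generated, and each of its elements is a commutator \cite{LOST11}. Send $x_1,y_1$ to a fixed pair with commutator $s$. Send $x_2,x_3$ to a fixed generating pair, and send $y_2,y_3,y_4$ to $1$. Finally send $x_4$ to an \emph{arbitrary} element $h\in I(W)'$. This defines a surjection $\rho_h:Q\to I(W)'$ with $\rho_h(\partial)=s$.

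Let $W_h$ be the $\Delta_0$-module obtained by composing $\theta$ with $\rho_h$ on $Q$ and with $\tau\rho_h$ on $\bar Q$. By Lemma \ref{lemma_theta}, the stabilizer of the cusp $0$ acts trivially on $W_h$, the element $T$ acts as a conjugate of $s^2$, and $\varsigma^*W_h\cong W_h^*$. By Schur's lemma, different $h$ give nonisomorphic modules. For large $m$, the normal subgroup $\Delta(2N)$ of bounded index still maps onto $I(W)'$.

\subsection{From the modular group to the torus}
Put
$$V=\Ind_{\Delta_0}^\Delta W_h=\bigoplus_{y\in\bP^1(\bF_N)}V_y.$$
It carries a form of the same kind as $W$, and $\varsigma^*V\cong V^*$. The element $T$ acts on $V_\infty$ as a conjugate of $s^2$. It permutes the other $N$ summands cyclically, and $T^N$ is the identity on them.

Let $S^\circ$ be the sphere $S$ with the images of the three points of order 2 removed. The point $x(0)$ is \emph{not} removed. Identify $S^\circ$ with $\bH/\Delta(2)$, preserving orientation. Then $V$ is a local system on $S^\circ$. Pull it back to $\bT\setminus\bT[2]$, and define
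$$M=M_h:=[2]_*x^*V.$$

\begin{prop}\label{prop_M}
The local system $M$ has the following properties.
\begin{enumerate}
\item It is invariant and absolutely irreducible, and it carries a form of the same kind as $W$.
\item Near $0$, the loop $c$ acts as the orthogonal sum of the identity on $V$ and three copies of $T^4$. In particular its eigenvalues have odd order, and
$$\rk M=4(N+1)m,\qquad\drop M=3\bigl((N-1)m+k\bigr).$$
\item The number of $h$ that give a fixed isomorphism class of $M$ is bounded by an absolute constant.
\end{enumerate}
\end{prop}

\begin{proof}
Each cusp of $\Delta(2)$ has monodromy conjugate to $T^2$, and $x$ is ramified to order 2 at the points of $\bT[2]$. So $x^*V$ has local monodromy $T^4$ at the three points of order 2, and trivial local monodromy at $0$. Since $s$ has odd order and $N$ is odd, $T^4-1$ has rank $k+(N-1)m$. This gives (b), and the statement about forms is clear.

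Every homeomorphism of the thrice-punctured sphere $S^\circ$ is isotopic to one induced by an element of $\PGL_2(\bZ)$. Such a map preserves the isomorphism class of $V$ if it preserves orientation, and sends it to $V^*$ otherwise. The maps $x$ and $[2]$ commute with $\GL_2(\bZ)$, so $M$ is invariant.

The $V_y$ are absolutely irreducible modules for $\Delta(2N)$. They are pairwise nonisomorphic, because for $\gamma\in\Delta$ the element $\gamma T^{2N}\gamma^{-1}$ has an eigenvalue of order $\ell$ on $V_{\gamma\infty}$ and on no other summand. The group $\Delta(2)$ permutes the summands transitively, so $V$ is absolutely irreducible on $S^\circ$. The map $\pi_1(\bT\setminus\bT[2])\to\pi_1(S^\circ)$ is onto, because the double cover $x$ is branched at $x(0)\in S^\circ$. So $x^*V$ is absolutely irreducible too. Its four translates by $\bT[2]$ are nonisomorphic, since each is unramified at a different point of $\bT[2]$. By Clifford theory $M$ is absolutely irreducible. This proves (a).

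The same argument shows that $M$ determines $x^*V$. This determines $V$ as a $\Delta(2)$-module, and hence $V_\infty=W_h$ as a $\Delta(2N)$-module. So $W_h$ is determined up to a character of the finite group $\Delta_0/\Delta(2N)$, which proves (c).
\end{proof}

Fix an eigenvalue $\lambda$ of $T^4$ of order $\ell$. It has multiplicity one. So $\lambda$ satisfies the hypotheses of Proposition \ref{prop_local}(b), and
$$M[\lambda]=\bigoplus_{0\ne\alpha\in(\bZ/2)^2}L_\alpha,$$
where the line $L_\alpha$ lies in the stalk of $x^*V$ near $\alpha/2$.

\begin{lemma}\label{lemma_A}
Let $e\in\bZ^2$ be primitive, and let $\alpha\in(\bZ/2)^2$ be nonzero.
\begin{enumerate}
\item If $\alpha\equiv e\pmod 2$, then $A_{\pm1}(e)L_\alpha=0$ and $A_{\pm2}(e)L_\alpha=L_\alpha$.
\item If $\alpha\not\equiv e\pmod 2$, then $A_i(e)L_\alpha=L_{\alpha+ie}$ when $N\mid i$, and $A_i(e)L_\alpha=0$ otherwise.
\end{enumerate}
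\end{lemma}

\begin{proof}
Under $[2]$, the loop $a_e^i$ lifts to a straight path from near $\alpha/2$ to near $(\alpha+ie)/2$. The path runs alongside the closed geodesic through $\alpha/2$ and $(\alpha+e)/2$. The map $x$ folds this geodesic onto an arc $J\subset S$. The image of the path follows the boundary of a thin neighborhood of $J$.

(a) For $i=\pm1$ the path ends near $0$, where $\lambda$ is not an eigenvalue. The arc $J$ joins $x(\alpha/2)$ to $x(0)\in S^\circ$. So for $i=\pm2$ the image of the path is homotopic to a small loop around $x(\alpha/2)$. This loop preserves $L_\alpha$.

(b) Now $J$ joins two punctures of $S^\circ$, and such an arc is unique up to isotopy. By the symmetry of $V$, we may assume that $J$ is the image of the geodesic from $0$ to $1$ in $\bH$. The image of the path then lifts to a curve that runs just above the semicircles joining consecutive integers, from the cusp $0$ to the cusp $\pm i$.

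For $r=\gamma\infty\in\bP^1(\bQ)$, let $\pi_r$ be the spectral projection of $V$ onto the $\lambda$-eigenline of $\gamma T^4\gamma^{-1}$. We have shown that $A_i(e)L_\alpha\ne0$ if and only if $\pi_{\pm i}\pi_0\ne0$. The projection $\pi_r$ has its image in $V_{r\bmod N}$, and it kills the other summands. So $\pi_{\pm i}\pi_0=0$ unless $N\mid i$. If $N\mid i$, then $T^{\pm i}$ is the identity on $V_0$, so $\pi_{\pm i}=T^{\pm i}\pi_0T^{\mp i}=\pi_0$.
\end{proof}

\section{The monodromy group of the convolution}\label{section_monodromy}

Let $H=M*K$, with monodromy representation $\rho:F\to I(H)$. By Proposition \ref{prop_basic}, $H$ is invariant and carries the kind of form that belongs to $G$. Its dimension is
\begin{equation}\label{eq_dimension}
d=27\bigl((N-1)m+k\bigr)+32(N+1)m=(59N+5)m+27k.
\end{equation}

By Proposition \ref{prop_local}, the eigenvalues of $c$ on $H$ of order divisible by $\ell$ are the $j$ Galois conjugates of $-\lambda$ over $\bF$. Each has multiplicity $3\cdot8=24$, and $c$ is scalar on the corresponding generalized eigenspaces. Raise $\rho(c)$ to the prime-to-$\ell$ part of its order, and call the result $g$. Then
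\begin{equation}\label{eq_g}
g^\ell=1,\qquad\operatorname{rank}(g-1)=24j\le192,\qquad g\text{ has }j+1<\ell-1\text{ distinct eigenvalues.}
\end{equation}
The space $E:=H[-\lambda]$ is an eigenspace of $g$. Let $G_0$ be the normal closure of $g$ in $\rho(F)$.

\subsection{Irreducibility and primitivity}
In this subsection we work over $\Fbar$. The spectral projection $\pi:H\to E$ is a polynomial in $g$. Let $\cA\subset\End E$ be the algebra $\pi\,\Fbar[G_0]\,\pi$.

\begin{lemma}\label{lemma_algebra}
$\cA=\End E$.
\end{lemma}

\begin{proof}
The space $E$ is the sum of the 24 lines $L_\alpha\otimes K_\beta$ with $\alpha,\beta\ne0$. We denote these lines by $(\alpha,\beta)$. Since $G_0$ is normal in $\rho(F)$, the algebra $\cA$ contains
$$D_i(e):=\pi\,a_e^{-i}\,\pi\,a_e^i\,\pi=C_{-i}(e)\,C_i(e)$$
for every $i$ and every primitive $e$. We may prescribe any nonzero classes for $e$ modulo 2 and modulo 3. We compute three of these operators from Lemma \ref{lemma_compression}, Lemma \ref{lemma_A} and \eqref{eq_B}, dropping $e$ from the notation.

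(1) We have $A_{\pm1}=0$, so $D_1$ is a nonzero multiple of $1\otimes B_{-1}B_1$. The operator $B_{-1}B_1$ is diagonal, and its kernel is the line $K_{-e}$. So a polynomial in $D_1$ is the projection onto $M[\lambda]\otimes K_{-e}$. Varying $e$, we see that $\cA$ contains the projection $p_\beta$ onto $M[\lambda]\otimes K_\beta$ for every $\beta\ne0$.

(2) The operator $C_{\pm2}$ is a combination of $1\otimes B_{\pm2}$ and $A_{\pm2}\otimes1$ with nonzero coefficients. Here $A_{\pm2}$ is diagonal, and it is nonzero only on the line $L_\alpha$ with $\alpha\equiv e\pmod2$. The four terms of $D_2$ shift $\beta$ by $2e$, $-2e$, $0$ and $0$. The only one that shifts $\beta$ by $2e$ is $A_{-2}\otimes B_2$. So if $\beta$ and $\beta+2e$ are nonzero, then $p_{\beta+2e}D_2p_\beta$ maps $(\alpha,\beta)$ onto $(\alpha,\beta+2e)$ and kills the other 23 lines. Varying $e$ and taking products, we see that $\cA$ contains $\bigoplus_\alpha\End(L_\alpha\otimes K[-1])$.

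(3) Let $\alpha\not\equiv e\pmod2$. On $(L_\alpha\oplus L_{\alpha+e})\otimes K[-1]$, the operator $C_{\pm N}$ is a combination of $1\otimes B_{\pm N}$ and $A_{\pm N}\otimes1$ with nonzero coefficients. Recall that $N$ is prime to 6. So the entry of $D_N$ from $(\alpha,\beta)$ to $(\alpha+e,\beta+Ne)$ comes from the single term $A_{-N}\otimes B_N$. It is nonzero when $\beta+Ne\ne0$. Thus $\cA$ connects each block found in (2) to each other block, and $\cA=\End E$.
\end{proof}

\begin{prop}\label{prop_primitive}
The group $G_0$ is irreducible and primitive on $H\otimes\Fbar$.
\end{prop}

\begin{proof}
Let $U\subset H$ be a nonzero $F$-submodule. By Proposition \ref{prop_basic}(d) and the irreducibility of $M$, the module $M^*$ embeds in $\cH(U^*)$. So $\lambda^{-1}$ is an eigenvalue of $c$ on $\cH(U^*)$. By Proposition \ref{prop_local}(a), $\lambda$ or $-\lambda$ is an eigenvalue of $c$ on $U$. Since $H[\lambda]=0$, we get $U\cap E\ne0$. Lemma \ref{lemma_algebra} then gives $E\subset U$.

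Apply the first part of this argument to $H^*\cong M^**K$. It shows that $-\lambda$ is an eigenvalue of $c$ on every nonzero quotient of $H$. It is not an eigenvalue on $H/U$, so $U=H$. Thus $F$ acts irreducibly.

By Clifford's theorem, $H$ is a direct sum of irreducible $G_0$-modules, and $E$ is the direct sum of its intersections with them. By Lemma \ref{lemma_algebra}, exactly one summand $H_1$ meets $E$, and $H_1$ contains $E$. No other summand is isomorphic to $H_1$, so $H_1$ is an isotypic component.

The group $F$ permutes the isotypic components. The loop $c$ preserves $E$, so it fixes $H_1$. Each $a_e$ fixes $H_1$ as well, since $C_1(e)\ne0$. These loops generate $F$, so $H_1=H$.

Finally, suppose that $G_0$ permutes the summands of a direct sum decomposition of $H$. A conjugate of $g$ that moved a summand would have every $\ell$th root of unity as an eigenvalue, contrary to \eqref{eq_g}. So $G_0$ fixes every summand, and the decomposition is trivial.
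\end{proof}

\subsection{Identifying the group}
We use the following form of a theorem of Hall, Liebeck and Seitz. A sharper version is \cite[Theorem 7.1]{GS03}.

\begin{thm}[{\cite[Theorem 4]{HLS92}}]\label{thm_HLS}
For every $R$ there is a $d_0$, independent of $p$, with the following property. Let $d\ge d_0$, and let $G_0$ be a finite irreducible primitive subgroup of $\GL_d(\Fbar_p)$ generated by elements $g$ with $\operatorname{rank}(g-1)\le R$. Then the last term of the derived series of $G_0$ is either an alternating group on its fully deleted permutation module, or one of the classical groups $\SL_d,\SU_d,\Sp_d,\Omega_d,\Omega^\pm_d$ in characteristic $p$ on its natural module.
\end{thm}

\begin{prop}\label{prop_image}
If $m$ exceeds an absolute constant, then $\rho(F)=I(H)'$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm_HLS} with $R=192$. Let $G_1$ be the resulting subgroup, which is normal in $\rho(F)$. If $G_1$ were alternating, then $g$ would be a scalar times a permutation of order $\ell$. It would have at least $\ell-1$ distinct eigenvalues, contrary to \eqref{eq_g}. So $G_1$ is classical.

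Let $\bF_0$ be the field over which the natural module of $G_1$ is defined. It is generated by the traces of $G_1$, so $\bF_0\subset\bF$. The normalizer of $G_1$ in $\GL_d(\Fbar)$ is generated by the scalars and the similitude group of this module over $\bF_0$; see \cite[\S2.10]{KL90}. Since $c$ is a commutator, $\rho(c)$ lies in the corresponding isometry group over $\bF_0$. In particular the eigenvalues of $c$ are permuted by $\nu\mapsto\nu^{|\bF_0|}$. Applying this to $-\lambda$, we find that $|\bF_0|$ is a power of $|\bF|$ modulo $\ell$. Since $p$ has order $j\,[\bF:\bF_p]$ modulo $\ell$, this forces $\bF_0=\bF$.

Thus $G_1$ is the derived isometry group of some form on the $\bF$-space $H$, possibly the zero form. Suppose first that we are not in the linear case. Then $G_1$ also preserves the given form on $H$. Its natural module admits at most one nonzero invariant bilinear or Hermitian form up to scalars, and none if $G_1=\SL_d(\bF)$. So $G_1=I(H)'$.

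In the linear case we must show that $G_1$ preserves no form. A bilinear form would make the spectrum of $c$ stable under inversion. By Proposition \ref{prop_local}, the eigenvalues of $c$ of order divisible by $\ell_5$ form one Galois orbit over $\bF_q$. This orbit is not stable under inversion, because $q$ has odd order modulo $\ell_5$. A Hermitian form, with $q=q_0^2$, would make the spectrum stable under $\nu\mapsto\nu^{-q_0}$. Then $-q_0$ would be a power of $q$ modulo $\ell_8$. This is impossible, since $-1\equiv q^4$ and $q_0$ has order 16. So again $G_1=I(H)'$.

It remains to see that $\rho(F)$ is no larger. Since $H$ is invariant, the character $\det\rho$ is fixed by $\SL_2(\bZ)$. The coinvariants of $\SL_2(\bZ)$ on $F^{\mathrm{ab}}=\bZ^2$ vanish, so $\det\rho=1$. This finishes the proof unless $H$ is orthogonal. In that case every isomorphism $\gamma^*H\cong H$ is a similitude, by Schur's lemma, and similitudes normalize $\Omega(H)$. So the character $F\to\SO(H)/\Omega(H)$ is also fixed by $\SL_2(\bZ)$, and is trivial.
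\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{section_proof}

Let $G$ be a finite simple classical group over $\bF_q$, with $q$ odd, whose natural module has large dimension $d$. We choose the parameters of \S\ref{ss_input} so that $I(H)'$ modulo its center is $G$. Then we count.

\subsection{The dimension}
Put $b=59N+5$. Since $N\equiv1\pmod3$, the number $b$ is prime to 3. Choose $k$ with
$$27k\equiv d\pmod{2b},\qquad 14\le k<14+2b,$$
and put $m=(d-27k)/b$. Then \eqref{eq_dimension} holds and $m$ is even. For large $d$ we have $m\ge d/(2b)$.

We need a unipotent $u$ for which $s-1$ has rank $k$. If $G$ is symplectic, then $d$ is even, and hence so is $k$. In this case let $u$ be an orthogonal sum of $(k-8)/2$ Jordan blocks of size 3. In the other cases let $u$ be an orthogonal sum of the required number of transvections, each acting on its own nondegenerate 4-dimensional space. Since $k$ is bounded, $W$ has room for these blocks once $d$ is large.

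By Proposition \ref{prop_image} we have now obtained $G$, except possibly when $G=\mathrm{P}\Omega_d^\pm(\bF_q)$. There we must also control the sign.

\subsection{The sign of an orthogonal form}
We use a finite field analogue of Meyer's signature function \cite{Mey73}. Let $\cL$ be a local system of symplectic $\bF_q$-spaces on a punctured oriented surface $\Sigma$. Let $w(\Sigma,\cL)$ be the class of the symmetric space $H^1_!(\Sigma,\cL)$ in the Witt group of $\bF_q$. This group has order 4, and its even-dimensional classes form a subgroup of order 2.

\begin{lemma}\label{lemma_witt}
To each isometry $y$ of a symplectic $\bF_q$-space of dimension at least 4, one can attach a Witt class $w(y)$, depending only on the isometry class of $y$, such that
\begin{enumerate}
\item $w(\Sigma,\cL)=\sum_iw(y_i)$, where the $y_i$ are the monodromies around the punctures;
\item $w(y\perp y')=w(y)+w(y')$;
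\item $\dim w(y)\equiv\operatorname{rank}(y-1)\pmod2$;
\item multiplying the symplectic form by a scalar multiplies $w(y)$ by that scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
The invariant $w(\Sigma,\cL)$ is additive when surfaces are glued along whole boundary circles. Indeed, the image $J$ of the $H^0$ of these circles is isotropic in $H^1_!$ of the union, and $J^\perp/J$ is the orthogonal sum of the spaces $H^1_!$ of the pieces.

For $n\ge2$ and $q$ odd, $\Sp_{2n}(\bF_q)$ is perfect and has trivial Schur multiplier. So a closed surface with a symplectic local system bounds a 3-manifold over which the local system extends. The image of $H^1$ of the 3-manifold is Lagrangian, so $w=0$ for closed surfaces.

Since the group is perfect, $y$ is the monodromy at the puncture of some once-punctured surface. Let $w(y)$ be the invariant of that surface. By the two facts above, $w(y)$ is well defined and (a) holds. Parts (b) and (d) are clear. Part (c) follows from the formula
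$$\dim H^1_!=(2\,\mathrm{genus}-2)\rk\cL+\operatorname{rank}(y-1)+2\dim H^0.\qedhere$$
\end{proof}

Suppose that $G$ is orthogonal and $d$ is even. Let $v$ be one of the transvection blocks of $u$. Multiply the symplectic form on its 4-dimensional space by a nonsquare, and call the resulting block $v'$. Replacing $v$ by $v'$ changes neither $d$ nor the isometry class of $W$. By Lemma \ref{lemma_witt}(c) and (d), the difference $w(v^8)-w(v'^8)$ is the nonzero even-dimensional class.

Now apply Lemma \ref{lemma_witt}(a) to $H=H^1_!(\Sigma_P,\cL)$. The monodromy around $P$ is unaffected by the replacement. Recall that $K$ has an orthonormal basis. By Proposition \ref{prop_M}(b), the monodromy around $0$ is the orthogonal sum of $3\cdot9=27$ copies of $v^8$ and a summand that is unaffected. Since 27 is odd, the replacement changes the Witt class of $H$. So one of the two choices gives the required sign, and it does so for every $h$.

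\subsection{Counting the quotients}
For each $h\in I(W)'$, Proposition \ref{prop_image} gives a surjection $F\to G$. By Proposition \ref{prop_characteristic}, its kernel $R_h$ is characteristic. We bound the fibres of the three maps
$$h\longmapsto M_h\longmapsto H=M_h*K\longmapsto R_h,$$
where local systems are taken up to isomorphism.

The first map has fibres of bounded size, by Proposition \ref{prop_M}(c).

For the second, fix $H$. By Proposition \ref{prop_basic}(d), every $M_h$ in the fibre has its dual embedded in $\cH(H^*)$, which has rank $18d$. These duals are irreducible of rank $4(N+1)m$, and $d\le59(N+1)m$ by \eqref{eq_dimension}. So the fibre has at most $18\cdot59/4<266$ elements.

For the third, a kernel determines the surjection onto $G$ up to $\Aut(G)$. Each surjection has $|Z|^2$ lifts to the quasisimple classical group, where $Z$ is its center. So a fibre has at most $|\Out(G)|\,|Z|^2\le d^3q$ elements.

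For large $m$ we have $|I(W)'|\ge q^{m^2/3}\ge q^{d^2/(12b^2)}$. Also $|G|\le q^{d^2}$. Hence, once $d$ exceeds an absolute constant, the number of distinct subgroups $R_h$ is at least
$$q^{d^2/(13b^2)}\ge|G|^{1/(13b^2)}.$$
This proves Theorem \ref{thm_main} with $\varepsilon=1/(13b^2)$.\qed

\section{Relation with noncongruence modular curves}\label{section_noncongruence}

For a surjection $\varphi:F_2\to G$, let $\Gamma_\varphi\le\SL_2(\bZ)$ be the stabilizer of its class modulo $\Inn(G)$. The curve $\bH/\Gamma_\varphi$ parametrizes elliptic curves with a $G$-cover branched only over the origin \cite{Chen18}. Conjecture 4.4.1 of \cite{Chen18} predicted that $\Gamma_\varphi$ is noncongruence whenever $G$ is not solvable. Counterexamples of type $\PSL_3$ and $\PSU_3$ were given in \cite{CLT}, where such surjections are described as empirically rare. In large rank there are polynomially many.

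\begin{cor}
Let $G$ be as in Theorem \ref{thm_main}. Then there are at least $|G|^\varepsilon$ surjections $\varphi:F_2\to G$, with distinct kernels, for which $\Gamma_\varphi$ contains the principal congruence subgroup of level 12.
\end{cor}

\begin{proof}
Take $\varphi$ to be one of the surjections constructed above. Its kernel is characteristic, so it induces a homomorphism $\SL_2(\bZ)\to\Out(G)$, whose kernel is $\Gamma_\varphi$. For $\gamma\in\SL_2(\bZ)$, an isomorphism $\gamma^*H\cong H$ is a similitude of $H$. So the image is a quotient of a subgroup of the similitude group modulo the scalars and $I(H)'$. The latter group is cyclic or a 2-group, and hence nilpotent.

A nilpotent group with cyclic abelianization is cyclic, and $\SL_2(\bZ)^{\mathrm{ab}}\cong\bZ/12$. So $\Gamma_\varphi$ contains the commutator subgroup of $\SL_2(\bZ)$, which is a congruence subgroup of level 12.
\end{proof}

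\begin{thebibliography}{LOST11}

\bibitem[Che18]{Chen18} W. Y. Chen, \emph{Moduli interpretations for noncongruence modular curves}, Math. Ann. \textbf{371} (2018).

\bibitem[CLT23]{CLT} W. Y. Chen, A. Lubotzky and P. H. Tiep, \emph{Finite simple characteristic quotients of the free group of rank 2}, arXiv:2308.14302.

\bibitem[Dor01]{Dor01} C. F. Doran, \emph{Algebraic and geometric isomonodromic deformations}, J. Differential Geom. \textbf{59} (2001).

\bibitem[DR00]{DR00} M. Dettweiler and S. Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. \textbf{30} (2000).

\bibitem[GS03]{GS03} R. M. Guralnick and J. Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003).

\bibitem[Hal08]{Hal08} C. Hall, \emph{Big symplectic or orthogonal monodromy modulo $\ell$}, Duke Math. J. \textbf{141} (2008).

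\bibitem[Han25]{Han25} L. Hanany, \emph{The Yang--Baxter equation and characteristic finite simple quotients of the free group of rank 2}, arXiv:2510.03210.

\bibitem[Han26]{Han26} L. Hanany, \emph{Representations of $\Aut(F_n)$ and the baby Wiegold conjecture}, arXiv:2612.18979.

\bibitem[HLS92]{HLS92} J. I. Hall, M. W. Liebeck and G. M. Seitz, \emph{Generators for finite simple groups, with applications to linear groups}, Quart. J. Math. Oxford \textbf{43} (1992).

\bibitem[Kat96]{Kat96} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton Univ. Press, 1996.

\bibitem[Kat15]{Kat15} N. M. Katz, \emph{Elliptic convolution, $G_2$, and elliptic surfaces}, Ast\'erisque \textbf{370} (2015).

\bibitem[KL90]{KL90} P. Kleidman and M. W. Liebeck, \emph{The subgroup structure of the finite classical groups}, Cambridge Univ. Press, 1990.

\bibitem[KW15]{KW15} T. Kr\"amer and R. Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015).

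\bibitem[LLL23]{LLL23} Y. H. J. Lam, A. Landesman and D. Litt, \emph{Finite braid group orbits on $\SL_2$-character varieties}, arXiv:2308.01376.

\bibitem[LOST11]{LOST11} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, \emph{Commutators in finite quasisimple groups}, Bull. London Math. Soc. \textbf{43} (2011).

\bibitem[LTW00]{LTW00} A. Lucchini, M. C. Tamburini and J. S. Wilson, \emph{Hurwitz groups of large rank}, J. London Math. Soc. \textbf{61} (2000).

\bibitem[Lub11]{Lub11} A. Lubotzky, \emph{Dynamics of $\Aut(F_n)$ actions on group presentations and representations}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[Mey73]{Mey73} W. Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. \textbf{201} (1973).

\bibitem[RV16]{RV} A. Roche and C. R. Vinroot, \emph{A factorization result for classical and similitude groups}, arXiv:1607.06647.

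\bibitem[Zsi92]{Zsi92} K. Zsigmondy, \emph{Zur Theorie der Potenzreste}, Monatsh. Math. Phys. \textbf{3} (1892).

\end{thebibliography}

\end{document}
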